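\documentclass[10pt]{article}
\usepackage{a4,times,amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{assumption}[theorem]{Assumption}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newcommand{\e}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ind}[1]{\mathbf{1}\{#1\}}
\newcommand{\avi}{\frac1n\sum_{i=1}^n}
\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\Cov}{Cov}

\title{Estimating a quantile regression coefficient\\
with many covariates: the critical dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
{\renewcommand{\thefootnote}{}\footnotetext{%
\emph{AMS subject classification:} Primary 62G05, 62G20, 62J05, 62C20.\\
\emph{Key words and phrases:} Regression quantile, increasing dimension,
kernel smoothing, degenerate U-statistic, bias correction,
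influence function, minimax rate.}}

{\small\noindent\textbf{Summary:}
We determine how many covariates are compatible with root-$n$ inference in
linear quantile regression. Suppose there are $p\le n/(\log n)^4$ sub-Gaussian
covariates and the conditional distribution function has smoothness $s\ge2$.
Then the minimax rate for a coefficient is $n^{-1/2}+(p/(n\log n))^{s/2}$.
It is attained by an estimator built from a kernel smoothed weighted
empirical distribution function of residuals. For $p=o(n^{1-1/s}\log n)$ this
estimator has the classical normal limit.\par}

\section{Introduction}

Consider the linear quantile regression model $Y=X^\top\beta+\e$, in which $X$
is a random vector in $\R^p$ and $P(\e\le0\mid X)=\tau$ for a fixed $\tau$ in
$(0,1)$. The conditional distribution function $F_x$ of $\e$ given $X=x$ has a
density $f_x$ and may depend on $x$ in an arbitrary way. From an i.i.d.\ sample
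$(X_1,Y_1),\dots,(X_n,Y_n)$ we wish to estimate $a^\top\beta$ for a given unit
vector $a$. For fixed $p$, the regression quantile of Koenker and Bassett
(1978) has influence function
\[
\ell(X,\e)=J^{-1}X\big(\tau-\ind{\e\le0}\big)
\quad\mbox{with}\quad J=E[f_X(0)XX^\top].
\]
Our question is how fast $p$ may grow with $n$ before root-$n$ inference on
$a^\top\beta$ becomes impossible. We answer it for sub-Gaussian covariates and
for $F_x$ of smoothness $s\ge2$. The case $s=2$ is the customary assumption of
a Lipschitz density. For $p\le n/(\log n)^4$ we construct an estimator
$\hat\beta$ with
\begin{equation}\label{A}
a^\top(\hat\beta-\beta)=\avi a^\top\ell(X_i,\e_i)+o_P(n^{-1/2})
+O_P\Big(\Big(\frac{p}{n\log n}\Big)^{s/2}\Big),
\end{equation}
and we prove that no estimator has a uniformly better rate than
$n^{-1/2}+(p/(n\log n))^{s/2}$.

The critical dimension is therefore
\[
p_*=n^{1-1/s}\log n .
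\]
Uniformly root-$n$ consistent estimators exist if and only if $p=O(p_*)$.
If $p=o(p_*)$, then $a^\top\hat\beta$ is asymptotically normal with the variance
known from fixed dimension,
\[
\sigma^2=\tau(1-\tau)\,a^\top J^{-1}E[XX^\top]J^{-1}a,
\]
and the usual sandwich confidence interval around it is valid. A Lipschitz
density gives $p_*=n^{1/2}\log n$, and a density with a bounded second
derivative gives $p_*=n^{2/3}\log n$. If the density has bounded derivatives of
all orders, $p$ may be any power of $n$ below the first. The estimator uses
only an upper bound for $s$. We assume neither sparsity of $\beta$ nor symmetry
of the errors.

The question goes back to Huber (1973). For smooth scores and errors that are
independent of the design it was pursued by Portnoy (1985), Mammen (1989) and
Lei, Bickel and El Karoui (2018). For regression quantiles, Welsh (1989) and
He and Shao (2000) obtain asymptotic normality if $p^3/n$ tends to zero, up to
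logarithmic factors; see also Belloni, Chernozhukov, Chetverikov and
Fern\'andez-Val (2019) and Pan and Zhou (2021). Smoothed versions of the
estimator were studied by Horowitz (1998) and Fernandes, Guerre and Horta
(2021). The closest work is He, Pan, Tan and Zhou (2023), who show for
sub-Gaussian covariates and Lipschitz densities that smoothing weakens the
requirement to $p^{8/3}=o(n)$. All these conditions for quantile regression
imply $p^2=o(n)$. Beyond that point a bias of order $p/n$ must be expected;
see Mammen (1996) for the residual empirical process and Bai, Mei, Wang and
Xiong (2021) for the coverage of fitted quantiles. Galvao and Kato (2016)
correct the leading bias in the special design of a panel with fixed effects.
For general covariates we know of no earlier root-$n$ result in our model with
$p^2/n\to\infty$, and of no lower bound that limits the dimension for all
estimators.

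More is known for smooth problems. For smooth estimating equations the
jackknife passes the barrier $p^2=o(n)$; see Cattaneo, Jansson and Ma (2019),
and Lin, Su, Mou, Ding and Wainwright (2024), who reach dimensions of about
$n^{2/3}$. For a known functional of smoothness $s$ of a $p$-dimensional
parameter, Koltchinskii and Zhilova (2021) and Koltchinskii (2022) find the
rate $n^{-1/2}+(p/n)^{s/2}$. These results do not apply here, because our score
is discontinuous and all the smoothness lies in the unknown functions $F_x$.
The rate also turns out to be different.

Our starting point is the method of M\"uller, Schick and Wefelmeyer (2004) for
the error distribution in nonparametric regression. They smooth the empirical
distribution function of the residuals with a kernel and take the residuals
from an estimator that is noisy but nearly unbiased. A Taylor expansion in the
estimation error then produces, apart from a linear term, degenerate
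U-statistics and other terms that are negligible. The quantile regression score
is a weighted empirical distribution function of residuals, evaluated at zero,
so it can be smoothed and expanded in the same way.

Two obstacles arise. First, the squared estimation error $p/n$ need not be
$o(n^{-1/2})$, so the higher order terms of the expansion have means that
matter. We therefore build the expansion into the estimator, in a form without
diagonal terms, and use it to imitate Newton steps for the \emph{population}
score. Secondly, the sharp rate requires a bandwidth that is \emph{smaller}
than the estimation error, by a factor $(\log n)^{1/2}$, and then no expansion
of fixed order is accurate. We use a band-limited kernel and a product of
differential operators that sums U-statistics of all orders.

Several of our tools have precedents. Bias correction by higher order
U-statistics is developed in Robins, Li, Tchetgen and van der Vaart (2008).
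Taylor polynomials evaluated at independent copies of an estimator are used by
Koltchinskii and Li (2023). Our product is an operator version of the Poisson
estimator of an exponential; see Beskos, Papaspiliopoulos, Roberts and
Fearnhead (2006). That unbiased estimation of a smooth approximation can gain a
logarithm is known from Lepski, Nemirovski and Spokoiny (1999). The lower bound
combines Lindeberg's replacement method with a small ball inequality of the
kind studied by Chen, Guntuboyina and Zhang (2016).

The result has three limitations. The upper bound does not cover
$n/(\log n)^4<p\le n$, a range far above $p_*$. The sub-Gaussian assumption
excludes localized designs such as spline bases. Finally, the estimator splits
the sample into a number of blocks that is fixed but grows quickly with $s$,
and we make no claim about its behavior in small samples.

The estimator and the two main results, Theorems \ref{thm:upper} and
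\ref{thm:lower}, are in Section 2. Section 3 collects inequalities, and
Section 4 treats the preliminary estimators and the smoothed score. In
Section 5 we prove Proposition \ref{prop:step}, on which (\ref{A}) rests.
The lower bound is proved in Section 6.

\section{The estimator and the main results}

We write $|\cdot|$ for the Euclidean norm and $\|\cdot\|$ for the operator
norm, and set
\[
\delta=\max(p/n,\,n^{-3/4})^{1/2}.
\]
The construction needs a kernel, a bandwidth $h$ and an integer $r\ge2$. Fix an
even, infinitely differentiable real function that equals one near zero and
vanishes outside $[-1,1]$, and let $k$ be its inverse Fourier transform. Then
$k$ decreases rapidly, $\int k(u)\,du=1$, and $\int u^jk(u)\,du=0$ for all
$j\ge1$. Our smooth substitute for $\ind{t\ge0}-\tau$ is
\[
\psi(t)=\int_{-\infty}^{t/h}k(u)\,du-\tau .
\]

Put $N_0=0$, $N_j=2+rN_{j-1}$ and $N=N_r+2$. Form $N$ disjoint blocks of
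$m=\lfloor n/N\rfloor$ observations. Let $\tilde\beta$ be the regression
quantile computed from the first block, and let
$e_i=X_i^\top\tilde\beta-Y_i$ be the negative residuals. From the second block
$I_2$ compute the estimator of Powell (1991),
\[
\tilde J=\frac1{2m\delta^{1/2}}\sum_{i\in I_2}
\ind{|e_i|\le\delta^{1/2}}X_iX_i^\top .
\]
Set $A=\tilde J^{-1}$, or $A=0$ if $\tilde J$ is singular. For any further
block $I$ define
\[
\xi_l=-AX_l\psi(e_l),\qquad
\bar\xi=\frac1m\sum_{l\in I}\xi_l,\qquad
T_x=\prod_{l\in I}\Big(1+\frac{x^\top\xi_l}{m}\,\partial\Big),
\]
where $\partial$ denotes differentiation of a function on $\R$. Thus
$\tilde\beta+\bar\xi$ is a smoothed one-step estimator. Given $\tilde\beta$ and
$A$, the operator $T_x$ is nearly unbiased for the shift by $x^\top E[\bar\xi]$.

We now define \emph{corrections} to the one-step estimator recursively. The
correction of level $0$ is the zero vector and uses no data. A correction $D$
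of level $j$ is computed from two blocks $I$ and $I'$ and from $r$ corrections
$D_1,\dots,D_r$ of level $j-1$, all based on different blocks, as
\begin{equation}\label{D}
D=D_1-\frac1m\sum_{i\in I'}AX_i\,G(X_i,e_i),\qquad
G(x,t)=\sum_{\nu=0}^r\frac{(x^\top D_1)\cdots(x^\top D_\nu)}{\nu!}\,
T_x\psi^{(\nu)}(t).
\end{equation}
It uses $N_j$ blocks besides the first two. Take a correction $D$ of level $r$,
with $\bar\xi$ from the block $I$ of its last step, and form
\[
\beta^*=\tilde\beta+\bar\xi+D .
\]
Our estimator $\hat\beta$ is the average of the $N$ versions of $\beta^*$
obtained by permuting the blocks cyclically. The variance is estimated by
$\hat\sigma^2=\tau(1-\tau)\,n^{-1}\sum_{i=1}^n(a^\top AX_i)^2$.

In the following conditions, $s\ge2$ and $B\ge1$ do not depend on $n$.

\begin{assumption}\label{ass:X}
For every unit vector $u$ we have $E[\exp((u^\top X)^2/B^2)]\le2$.
\end{assumption}

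\begin{assumption}\label{ass:F}
For every $x$ we have $F_x(0)=\tau$, and $f_x$ is bounded by $B$ and Lipschitz
with constant $B$. The eigenvalues of $J$ are at least $1/B$.
\end{assumption}

\begin{assumption}\label{ass:S}
For every $x$ there is a polynomial $P_x$ of degree less than $s$ such that
$|F_x(t)-P_x(t)|\le B|t|^s$ for all $t$.
\end{assumption}

\begin{assumption}\label{ass:H}
We have $p\le n/(\log n)^4$, $r\ge5s-8$ and
$\delta(\kappa\log n)^{-1/2}\le h\le\delta$, where $\kappa$ is the constant of
Theorem \ref{thm:upper}.
\end{assumption}

Assumption \ref{ass:X} allows an intercept and dependent coordinates.
Assumption \ref{ass:S} holds if the $F_x$ lie in a H\"older ball of order $s$.
For $s=2$ it follows from Assumption \ref{ass:F}. Let $\mathcal P(p,s,B)$ be the
set of distributions of $(X,Y)$ that satisfy Assumptions \ref{ass:X} to
\ref{ass:S}. All order symbols are uniform over this set and over unit vectors
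$a$. Inequalities are asserted for large $n$, and $C$ denotes constants that do
not depend on $n$ or $p$. Since $\kappa\le1$ and $\delta\le(\log n)^{-2}$,
Assumption \ref{ass:H} gives
\begin{equation}\label{hd}
\delta^{5/4}\le h\le\delta,\qquad \delta^2/h^2\le\kappa\log n,\qquad
h^s+n^{-3/4}\le2\delta^2 .
\end{equation}
We abbreviate $\ell_i=\ell(X_i,\e_i)$ and $\Delta=\tilde\beta-\beta$.

\begin{theorem}\label{thm:upper}
There is a $\kappa$ in $(0,1]$, depending only on $B$, $r$ and the kernel, such
that under Assumptions \ref{ass:X} to \ref{ass:H},
\[
a^\top(\hat\beta-\beta)=\avi a^\top\ell_i+o_P(n^{-1/2})+O_P(h^s).
\]
For $h=\delta(\kappa\log n)^{-1/2}$ this is (\ref{A}). With this bandwidth and
$p=o(n^{1-1/s}\log n)$, the statistic
$n^{1/2}a^\top(\hat\beta-\beta)/\hat\sigma$ is asymptotically standard normal.
\end{theorem}

\begin{proof}
By Lemma \ref{lm:pilot}, the event
\begin{equation}\label{good}
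|\Delta|\le M\delta,\qquad \|A-J^{-1}\|\le M\delta^{1/2}
\end{equation}
has probability arbitrarily close to one if $M$ is large. Condition on the
first two blocks. Proposition \ref{prop:step} below, with $j=r$, and
Chebyshev's inequality give
\[
a^\top(\beta^*-\beta)=\frac1m\sum_{i\in I'}a^\top\ell_i
+O_P\big(\delta^{(3+r)/2}+h^s+n^{-3/4}+\delta^{1/2}n^{(\theta-1)/2}\big),
\qquad\theta=\frac1{r+9}.
\]
By (\ref{hd}) and $r\ge5s-8$ we have
$\delta^{(3+r)/2}\le h^{2(3+r)/5}\le h^{2s-2}\le h^s$. If
$\delta\le n^{-2\theta}$, the last term of the remainder is at most
$n^{-(1+\theta)/2}$. Otherwise it is at most $h^s$, because
$(5s+1)\theta\le1$ and hence
\[
h^s\ge\delta^{5s/4}\ge n^{-5s\theta/2}\ge n^{(\theta-1)/2}.
\]
Under the cyclic permutations each block serves exactly once as the block $I'$
of the last step. Fewer than $N$ observations are unused, and including them
changes the average of the $a^\top\ell_i$ by $O_P(1/n)$. This proves the
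expansion. It implies (\ref{A}), since $h^s\le n^{-3/4}$ when $\delta^2>p/n$.

The eigenvalues of $J$ and of $E[XX^\top]$ are bounded, and they are bounded
away from zero since $J\le B\,E[XX^\top]$. So $\sigma^2$ is bounded away from
zero, and $a^\top\ell_i$ has bounded fourth moment. Lyapunov's theorem applies.
Finally $\hat\sigma^2-\sigma^2=o_P(1)$ by Lemma \ref{lm:pilot} and (\ref{cov}).
\end{proof}

The next proposition says that each level reduces the bias by a factor
$\delta^{1/2}$, and it bounds the random error that is not explained by the
influence function. Its proof is the subject of Section 5.

\begin{proposition}\label{prop:step}
Let Assumptions \ref{ass:X} to \ref{ass:H} hold, with $\kappa$ small enough in
terms of $B$, $r$ and the kernel. Fix $M$, and treat $\tilde\beta$ and the
symmetric matrix $A$ as non-random and subject to (\ref{good}). Put
$\mu=E[\bar\xi]$ and $\theta_j=(r+9)^{j-r-1}$. For $j=1,\dots,r$, the
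correction (\ref{D}) of level $j$ satisfies
\begin{align}
|\Delta+\mu+E[D]|&=O\big(\delta^{(3+j)/2}+h^s+n^{-3/4}\big),\label{bias}\\
\Big\|\Cov\Big(\bar\xi+D-\frac1m\sum_{i\in I'}\ell_i\Big)\Big\|
&\le\delta\,n^{\theta_j-1}.\label{var}
\end{align}
\end{proposition}

Our second theorem shows that the rate in (\ref{A}) cannot be improved. Here
$\beta_1$ is the first coordinate of $\beta$.

\begin{theorem}\label{thm:lower}
Let $s\ge2$. There are positive constants $B_0$ and $c$, depending only on $s$
and $\tau$, such that for $B\ge B_0$, all large $n$ and $1\le p\le n$,
\[
\inf_{\hat t}\ \sup_{P\in\mathcal P(p,s,B)}
P\Big(|\hat t-\beta_1|\ge c\,n^{-1/2}+c\Big(\frac p{n\log n}\Big)^{s/2}\Big)
\ge\frac13 ,
\]
where the infimum is over all estimators.
\end{theorem}

The proof uses one known design. Its first coordinate may be an intercept or a
Bernoulli treatment indicator, and the others are standard normal. The
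functions $F_x$ in the proof lie in a H\"older ball of order $s$. Adding
covariates with coefficient zero shows that the bound for $p=n$ persists for
$p>n$.

\section{Auxiliary results}

We begin with standard consequences of Assumption \ref{ass:X}; see Vershynin
(2012). For each fixed $j$ we have $E|u^\top X|^j\le C|u|^j$ and
$E|X|^j\le Cp^{j/2}$. If $V_1,\dots,V_m$ are i.i.d.\ vectors in $\R^p$ that
satisfy Assumption \ref{ass:X}, and $p\le m$, then by Remark 5.40 there,
\begin{equation}\label{cov}
\Big\|\frac1m\sum_{i=1}^mV_iV_i^\top-E[V_1V_1^\top]\Big\|=O_P((p/m)^{1/2}).
\end{equation}

\begin{lemma}\label{lm:X}
Let Assumption \ref{ass:X} hold. For every square-integrable $g(X)$,
\begin{equation}\label{bessel}
|E[Xg(X)]|^2\le B^2E[g^2(X)].
\end{equation}
There is also a constant $C$, depending only on $B$, such that
\begin{equation}\label{mgf}
E[\exp(\lambda|X|^2)]\le\exp(C\lambda p),\qquad0\le\lambda\le1/C.
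\end{equation}
\end{lemma}

\begin{proof}
For unit vectors $u$ we have $E[(u^\top X)^2]\le B^2$. The Cauchy--Schwarz
inequality applied to $E[u^\top Xg(X)]$ gives (\ref{bessel}). The centered
vector $X_0=X-E[X]$ satisfies $|X|^2\le2|X_0|^2+2B^2$ and
$E[\exp(u^\top X_0)]\le\exp(C|u|^2)$ for all $u$. With an independent standard
normal vector $Z$,
\[
E[e^{2\lambda|X_0|^2}]=E[e^{2\lambda^{1/2}Z^\top X_0}]
\le E[e^{4C\lambda|Z|^2}]=(1-8C\lambda)^{-p/2}.
\]
This yields (\ref{mgf}).
\end{proof}

Note that (\ref{bessel}) is free of the dimension. Together with the next
lemma it will control the degenerate U-statistics of all orders at once.

\begin{lemma}\label{lm:ES}
Let $Z_1,\dots,Z_q$ be independent square-integrable random vectors. Let
$U=U(Z_1,\dots,Z_q)$ be real and affine in each argument, with gradient
$\nabla_lU$ in the $l$-th argument. Then
\[
\Var U\le\sum_{l=1}^q\|\Cov Z_l\|\,E|\nabla_lU|^2 .
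\]
\end{lemma}

\begin{proof}
By the inequality of Efron and Stein (1981), $\Var U$ is at most the sum over
$l$ of the expected conditional variances of $U$ given all arguments but the
$l$-th. Since $\nabla_lU$ does not depend on $Z_l$, this conditional variance
is $(\nabla_lU)^\top(\Cov Z_l)\nabla_lU$.
\end{proof}

Let $\mathcal B$ be the space of bounded real functions on $\R$ that extend to
entire functions of exponential type at most $1/h$. It contains $\psi$ and all
averages of translates of $\psi$. The sharp form of Bernstein's inequality
(Boas, 1954, Section 11.4) states that $g^2+h^2g'^2\le\|g\|_\infty^2$ on $\R$
for $g$ in $\mathcal B$. Hence $\mathcal B$ is closed under differentiation,
and for real $c$,
\begin{equation}\label{bern}
\|g'\|_\infty\le h^{-1}\|g\|_\infty,\qquad
\|g+cg'\|_\infty\le(1+c^2/h^2)^{1/2}\|g\|_\infty .
\end{equation}
If $g$ is also square-integrable, its Fourier transform vanishes outside
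$[-1/h,1/h]$. By Plancherel's identity, (\ref{bern}) then holds for the norm
$\|\cdot\|_2$ of $L_2(\R)$ as well.

\begin{lemma}\label{lm:shift}
Let $\eta_1,\dots,\eta_m$ be i.i.d.\ with mean $y/m$ and second moment $v/m$.
Put $W=\exp(v/h^2)$ and $T=\prod_{l=1}^q(1+\eta_l\partial)$ with $q\le m$.
For $g$ in $\mathcal B$ and real $t$,
\begin{align}
E[(Tg(t))^2]&\le W\|g\|_\infty^2,\label{T1}\\
E[(Tg(t)-g(t))^2]&\le(v+y^2)W\|g'\|_\infty^2.\label{T2}
\end{align}
Both bounds remain true if the left-hand sides are integrated over $t$ and
$\|\cdot\|_\infty$ is replaced by $\|\cdot\|_2$. If $q=m$, then
\begin{equation}\label{T3}
|E[Tg(t)]-g(t+y)|\le\frac{y^2}{2m}W^{1/2}\|g''\|_\infty .
\end{equation}
\end{lemma}

\begin{proof}
By (\ref{bern}), $T$ increases the square of either norm by at most the factor
$\prod_l(1+\eta_l^2/h^2)$. Its expectation is $(1+v/(mh^2))^q\le W$. This gives
both versions of (\ref{T1}).

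Let $T^{(l)}$ be $T$ with the $l$-th factor omitted. The derivative of $Tg(t)$
with respect to $\eta_l$ is $T^{(l)}g'(t)$, so Lemma \ref{lm:ES} gives
\[
\Var Tg(t)\le\frac vm\sum_{l=1}^qE[(T^{(l)}g'(t))^2].
\]
By (\ref{T1}) this accounts for the term with $v$ in either version of
(\ref{T2}). With $c=y/m$ we have
\[
E[Tg]-g=(1+c\partial)^qg-g=c\sum_{j=0}^{q-1}(1+c\partial)^jg'.
\]
Since $c^2\le v/m$, each operator $(1+c\partial)^j$ with $j\le m$ increases
either norm by at most $W^{1/2}$. This accounts for the term with $y^2$.

Finally let $\Sigma$ be the shift by $c$. Then
\[
(1+c\partial)^m-\Sigma^m=\sum_{j=0}^{m-1}
(1+c\partial-\Sigma)\,(1+c\partial)^j\,\Sigma^{m-1-j}.
\]
Taylor's formula gives
$\|(1+c\partial-\Sigma)g\|_\infty\le c^2\|g''\|_\infty/2$, and (\ref{T3})
follows.
\end{proof}

\section{Properties of the preliminary estimators and the score}

The first lemma is of a familiar type; compare Pan and Zhou (2021). We include
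the short proof.

\begin{lemma}\label{lm:pilot}
Let Assumptions \ref{ass:X} and \ref{ass:F} hold, and let $\delta\to0$. Then
$|\Delta|=O_P(\delta)$ and $\|A-J^{-1}\|=O_P(\delta^{1/2})$.
\end{lemma}

\begin{proof}
Let $\rho(t)=t(\tau-\ind{t<0})$. The vector $\Delta$ minimizes the convex
function
\[
Q_m(u)=\frac1m\sum_{i=1}^m\big(\rho(\e_i-X_i^\top u)-\rho(\e_i)\big).
\]
For $|u|$ below a constant, its expectation satisfies
\[
Q(u)=E\int_0^{X^\top u}(F_X(t)-\tau)\,dt
\ge\frac12u^\top Ju-\frac B6E|X^\top u|^3\ge\frac{|u|^2}{4B}.
\]
Since $\rho$ is Lipschitz with constant one, symmetrization and the contraction
principle (Ledoux and Talagrand, 1991, Theorem 4.12) give, with independent
random signs $\zeta_i$,
\[
E\sup_{|u|\le t}|Q_m(u)-Q(u)|\le4t\,E\Big|\frac1m\sum_{i=1}^m\zeta_iX_i\Big|
\le Ct\delta .
\]
Take $t=M\delta$. By Markov's inequality, $Q_m$ is positive on the sphere
$|u|=M\delta$ with probability at least $1-C/M$. In that case convexity and
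$Q_m(0)=0$ force $|\Delta|<M\delta$.

Now condition on $\tilde\beta$. Since $f_x$ is Lipschitz, for $i$ in $I_2$,
\[
\Big|\frac{P(|e_i|\le\delta^{1/2}\mid X_i=x)}{2\delta^{1/2}}-f_x(0)\Big|
\le B(\delta^{1/2}+|x^\top\Delta|).
\]
Hence $\|E[\tilde J]-J\|\le C(\delta^{1/2}+|\Delta|)$. Relation (\ref{cov}) for
$V_i=\ind{|e_i|\le\delta^{1/2}}X_i$ gives
$\|\tilde J-E[\tilde J]\|=O_P(\delta^{1/2})$. The second assertion follows
because $\|J^{-1}\|\le B$.
\end{proof}

The smoothed population score at the parameter $\beta+z$ is
\[
S(z)=E[XH_X(X^\top z)],
\]
where
\[
H_x(t)=E[\psi(t-\e)\mid X=x]=\int F_x(t-hu)k(u)\,du-\tau .
\]
The function $H_x$ belongs to $\mathcal B$, and
$H_x^{(\nu)}(t)=E[\psi^{(\nu)}(t-\e)\mid X=x]$.

\begin{lemma}\label{lm:score}
Let Assumptions \ref{ass:X} to \ref{ass:H} hold. Then for all $x$ and $t$,
\begin{equation}\label{H}
|H_x(0)|\le Ch^s,\qquad|H_x'(t)-f_x(0)|\le C(|t|+h),\qquad
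\|H_x^{(\nu)}\|_\infty\le Ch^{2-\nu},\quad\nu\ge2.
\end{equation}
If (\ref{good}) holds and $|z|\le M\delta$, then
\begin{equation}\label{newton}
|z-AS(z)|\le C(\delta^{1/2}|z|+h^s).
\end{equation}
\end{lemma}

\begin{proof}
The moments of $k$ vanish, so $\int P_x(-hu)k(u)\,du=P_x(0)=\tau$. Thus
Assumption \ref{ass:S} gives the first bound. The second bound and the case
$\nu=2$ of the third follow from $H_x'(t)=\int f_x(t-hu)k(u)\,du$ and the
Lipschitz property of $f_x$. For $\nu>2$ use (\ref{bern}).

The first two bounds imply $|H_x(t)-f_x(0)t|\le C(h^s+h|t|+t^2)$. Put
$t=X^\top z$, multiply by $|u^\top X|$ for a unit vector $u$, and take
expectations. This gives $|S(z)-Jz|\le C(h^s+h|z|+|z|^2)$. Since $\|A\|\le C$
and $|z-AJz|\le C\delta^{1/2}|z|$, we arrive at (\ref{newton}).
\end{proof}

\section{Proof of Proposition \ref{prop:step}}

We use induction on $j$. The corrections $D_1,\dots,D_r$ in (\ref{D}) are
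i.i.d.\ and independent of the blocks $I$ and $I'$. Write
\[
d=E[D_1],\qquad z=\Delta+\mu+d,\qquad\theta=\theta_{j-1}.
\]
We may assume that
\begin{equation}\label{IH}
|z|=O\big(\delta^{(2+j)/2}+h^s+n^{-3/4}\big),\qquad
\|\Cov D_1\|\le n^{\theta-1}.
\end{equation}
Indeed, for $j=1$ we have $D_1=0$ and $z=\Delta+\mu=\Delta-AS(\Delta)$, so
(\ref{newton}) applies. For $j>1$ we use (\ref{bias}) and (\ref{var}) at level
$j-1$, and the fact that block averages of the $\xi_l$ and of the $\ell_i$ have
covariance matrices of norm $O(1/n)$. By (\ref{hd}), both $z$ and $\Delta+\mu$
are of order $\delta^{3/2}$. Therefore
\begin{equation}\label{sizes}
|\mu|=O(\delta),\qquad|d|=O(\delta^{3/2})=O(\delta^{1/4}h).
\end{equation}

We shall apply Lemma \ref{lm:shift} for fixed $x$ with
$\eta_l=x^\top\xi_l/m$. The corresponding quantities are
\[
y(x)=x^\top\mu,\qquad v(x)=\frac1mE[(x^\top\xi_l)^2]\le\frac{C_0|x|^2}n,\qquad
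W(x)=\exp(v(x)/h^2).
\]
Since $\|A\|\le2B$ for large $n$, the constant $C_0$ depends only on $B$, $r$
and the kernel, and not on $M$. We have $1/(nh^2)\le n^{-1/4}\log n\to0$ and
$p/(nh^2)\le\kappa\log n$. So (\ref{mgf}) gives $E[W^4(X)]\le n^{C_1\kappa}$
with a constant $C_1$ of the same kind. We choose
$\kappa\le\min(1,4\theta_0/C_1)$ and obtain
\begin{equation}\label{W}
E[W^4(X)]^{1/4}\le n^{\theta_0}\le n^\theta .
\end{equation}
Let $w(x)=E[(x^\top D_1)^2]\le(x^\top d)^2+n^{\theta-1}|x|^2$, and define
\[
\Lambda(x)=W(x)\Big(1+\frac{v(x)+y^2(x)+w(x)+(x^\top\Delta)^2}{h^2}\Big)^r .
\]
At $x=X$, the numerator of the fraction has $L_q$-norm $O(n^\theta\delta^2)$
for every fixed $q$. By (\ref{hd}), (\ref{W}) and the Cauchy--Schwarz
inequality,
\begin{equation}\label{Lam}
E[(a^\top AX)^2\Lambda(X)]\le C\,E[\Lambda^2(X)]^{1/2}\le C\lambda_n,\qquad
\lambda_n=(\log n)^rn^{(r+1)\theta}.
\end{equation}

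Let $\mathcal G$ be the $\sigma$-field generated by $D_1,\dots,D_r$ and the
block $I$. Let $(X,\e)$ be independent of $\mathcal G$, and put
$e=X^\top\Delta-\e$. Since $T_x$ is a differential operator of finite order
with $\mathcal G$-measurable coefficients,
\begin{equation}\label{Gbar}
\bar G(x)=E[G(x,e)\mid X=x,\mathcal G]
=\sum_{\nu=0}^r\frac{(x^\top D_1)\cdots(x^\top D_\nu)}{\nu!}\,
T_xH_x^{(\nu)}(x^\top\Delta).
\end{equation}

\paragraph{The mean.}
The factors in each term of (\ref{Gbar}) are independent. By (\ref{T3}) and
(\ref{H}),
\[
\Big|E[\bar G(x)]-\sum_{\nu=0}^r\frac{(x^\top d)^\nu}{\nu!}
H_x^{(\nu)}\big(x^\top(\Delta+\mu)\big)\Big|
\le\frac Cn\,y^2(x)W^{1/2}(x)\Big(1+\frac{|x^\top d|}h\Big)^r .
\]
The sum on the left is a Taylor polynomial. By (\ref{H}) it differs from
$H_x(x^\top z)$ by at most $Ch^2(|x^\top d|/h)^{r+1}$. Put $x=X$, multiply by
$|u^\top X|$ for a unit vector $u$, and take expectations. H\"older's
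inequality, (\ref{sizes}) and (\ref{W}) give
\[
|E[XG(X,e)]-S(z)|\le C\big(n^{\theta_0-1}+h^2\delta^{(r+1)/4}\big)
\le C(n^{-3/4}+h^s).
\]
In the last step we used $\delta^{1/4}\le h^{1/5}$ and $(r+1)/5\ge s-2$. Since
\[
\Delta+\mu+E[D]=z-A\,E[XG(X,e)],
\]
relation (\ref{bias}) now follows from (\ref{newton}) and (\ref{IH}).

\paragraph{The conditional variance.}
Let $R=a^\top(\bar\xi+D-m^{-1}\sum_{i\in I'}\ell_i)$ and
$\varphi=\ind{\e\le0}-\tau$. Given $\mathcal G$, the variable $R$ is a constant
plus an average of $m$ independent copies of
$a^\top J^{-1}X\varphi-a^\top AX\,G(X,e)$. By (\ref{good}),
\begin{equation}\label{cv}
E[\Var(R\mid\mathcal G)]
\le\frac Cn\Big(\delta+E\big[(a^\top AX)^2(G(X,e)-\varphi)^2\big]\Big).
\end{equation}
Given $X=x$, the variable $e$ has a density bounded by $B$, and
$\varphi=\ind{e\ge x^\top\Delta}-\tau$. Hence
\[
E[(G(x,e)-\varphi)^2\mid X=x]
\le B\int E\big[(G(x,t)-\ind{t\ge x^\top\Delta}+\tau)^2\big]\,dt .
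\]
We split the function under the square into $r+2$ terms. Since
$\|\psi^{(\nu)}\|_2^2\le Ch^{1-2\nu}$ for $1\le\nu\le r$, the integrated
versions of (\ref{T1}) and (\ref{T2}) give
\begin{align*}
\int(\psi(t)-\ind{t\ge x^\top\Delta}+\tau)^2\,dt&\le C(h+|x^\top\Delta|),\\
E\|T_x\psi-\psi\|_2^2&\le C(v(x)+y^2(x))W(x)/h,\\
E\|(x^\top D_1)\cdots(x^\top D_\nu)T_x\psi^{(\nu)}\|_2^2
&\le Cw^\nu(x)W(x)h^{1-2\nu},\qquad\nu=1,\dots,r.
\end{align*}
Each right-hand side is at most $Ch\Lambda(x)$. From (\ref{cv}), (\ref{Lam})
and $h\le\delta$ we get
\begin{equation}\label{V1}
E[\Var(R\mid\mathcal G)]\le C\delta\lambda_n/n .
\end{equation}

\paragraph{The variance of the conditional mean.}
Write $E_X$ for integration over $X$ alone. Since $E[\ell_i]=0$,
\[
U=E[R\mid\mathcal G]=a^\top(\bar\xi+D_1)-E_X[(a^\top AX)\bar G(X)].
\]
This is affine in each of the independent vectors $\xi_l/m$, $l\in I$, and
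$D_1,\dots,D_r$. The norms of their covariance matrices sum to at most
$Cn^{\theta-1}$. Let $Z$ be one of these vectors. Put $\iota=1$ if $Z$ is $D_1$
or one of the $\xi_l/m$, and $\iota=0$ otherwise. The gradient of $U$ with
respect to $Z$ is
\[
\nabla U=\iota a-E_X[X(a^\top AX)\Gamma(X)],
\]
where $\Gamma(x)$ is the derivative of (\ref{Gbar}) with respect to the scalar
$x^\top Z$.

Let $T$ stand for $T_x$ if $Z$ is one of the corrections, and for $T_x$ without
its $l$-th factor if $Z=\xi_l/m$. Differentiation with respect to
$x^\top\xi_l/m$ replaces $T_xH_x^{(\nu)}$ by $TH_x^{(\nu+1)}$. Differentiation
with respect to $x^\top D_i$ deletes that factor from the terms that contain
it, and deletes all other terms. In both cases $\Gamma(x)$ equals
$\iota\,TH_x'(x^\top\Delta)$ plus at most $r$ terms of the form
\[
c\,(x^\top D_{i_1})\cdots(x^\top D_{i_\nu})\,TH_x^{(\nu+1)}(x^\top\Delta),
\qquad1\le\nu\le r,
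\]
with $0\le c\le1$ and distinct indices. By (\ref{T1}) and (\ref{H}), such a
term has second moment at most $Cw^\nu(x)W(x)h^{2-2\nu}$. By (\ref{T2}) and
(\ref{H}),
\[
E\big[(TH_x'(x^\top\Delta)-f_x(0))^2\big]
\le C\big((v(x)+y^2(x))W(x)+(x^\top\Delta)^2+h^2\big).
\]
Together these bounds give
$E[(\Gamma(x)-\iota f_x(0))^2]\le Ch^2\Lambda(x)$. Now write
\[
\nabla U=\iota(a-JAa)-E_X\big[X(a^\top AX)(\Gamma(X)-\iota f_X(0))\big].
\]
We bound the first term by (\ref{good}) and the second by (\ref{bessel}) and
(\ref{Lam}). This yields $E|\nabla U|^2\le C(\delta+h^2\lambda_n)$, and
Lemma \ref{lm:ES} gives
\begin{equation}\label{V2}
\Var U\le C\delta\lambda_nn^{\theta-1}.
\end{equation}

Adding (\ref{V1}) and (\ref{V2}), we find for large $n$ and every unit vector
$a$ that
\[
\Var R\le C\delta(\log n)^rn^{(r+2)\theta-1}\le\delta\,n^{(r+9)\theta-1}
=\delta\,n^{\theta_j-1}.
\]
This is (\ref{var}), and the induction is complete. \qed

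\section{Proof of Theorem \ref{thm:lower}}

Let $q=p-1$ and $X=(V,Z^\top)^\top$. Here $Z$ is standard normal in $\R^q$, and
$V$ is independent of $Z$ with values in $\{0,1\}$ and $P(V=1)\ge1/2$. Let
$F_0$ be the normal distribution function with variance one and $\tau$-quantile
zero, and let $f_0$ be its density. It suffices to obtain the two terms of the
rate separately.

For the first term, let $\e$ have distribution $F_0$ independently of $X$, and
compare $\beta=0$ with $\beta=(n^{-1/2}/2,0,\dots,0)^\top$. The
Kullback--Leibler divergence between the two laws of the sample is at most
$1/8$, so their total variation distance is at most $1/4$. Under one of them,
any estimator errs by at least $n^{-1/2}/4$ with probability at least $3/8$.

For the second term we may assume $q\ge4\log n$, since otherwise the first term
dominates. Set
\[
\delta_0=\frac12(q/n)^{1/2},\qquad g=\frac{c_0\delta_0}{(32\log n)^{1/2}},\qquad
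\zeta(t)=-g^se^{-t^2}\cos(t/g),
\]
with a constant $c_0$ in $(0,1)$ to be chosen. The constants $C$ below do not
depend on $c_0$.

\paragraph{Two models.}
We have
\begin{equation}\label{zeta}
|\zeta'(t)|\le g^{s-1}(1+2|t|)e^{-t^2}\le Cgf_0(t),
\end{equation}
and $g\to0$. So $F_1=F_0+\zeta$ is a distribution function with density between
$f_0/2$ and $2f_0$. Since $F_1(0)=\tau-g^s$ and $2f_0\le1$, its
$\tau$-quantile $\vartheta$ satisfies $\vartheta\ge g^s$, and $\vartheta\to0$.
The derivative of order $j$ of $\zeta$ is $O(g^{s-j})$. For
$j=\lceil s\rceil-1$ this implies
\[
|\zeta^{(j)}(t)-\zeta^{(j)}(t')|\le C\min(g^{s-j},g^{s-j-1}|t-t'|)
\le C|t-t'|^{s-j}.
\]
Thus $F_0$ and $F_1$ lie in a fixed H\"older ball of order $s$.

For $b$ in $\R^q$ let $Y=Z^\top b+U$. In model $0$, the variable $U$ has
distribution $F_0$ independently of $X$. In model $1$, its conditional
distribution function given $X$ is $F_0+V\zeta$. The coefficient vectors are
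$(0,b^\top)^\top$ and $(\vartheta,b^\top)^\top$, and the errors are $U$ and
$U-\vartheta V$. Both models belong to $\mathcal P(p,s,B)$ if $B$ exceeds a
constant $B_0$.

Draw $b$ uniformly from the ball of radius $\delta_0$. Given $b$, draw
observations $1,\dots,j$ from model $1$ and the other $n-j$ from model $0$, all
independently. Let $\mathbb P_j$ be the resulting law of the sample. We shall
show that, uniformly in $j$, the total variation distance satisfies
\begin{equation}\label{tv}
d_{TV}(\mathbb P_{j-1},\mathbb P_j)\le C(\log n)^{1/2}n^{-2}.
\end{equation}
Then $d_{TV}(\mathbb P_0,\mathbb P_n)\to0$. We have $\beta_1=0$ under
$\mathbb P_0$ and $\beta_1\ge g^s$ under $\mathbb P_n$. So in one of the two
models, and for some $b$, any estimator errs by at least $g^s/2$ with
probability at least $1/2-o(1)$. This proves the theorem.

\paragraph{The posterior is spread out.}
Fix $j$, and let $\mathcal O$ denote all observations but the $j$-th. The joint
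law of $(b,\mathcal O)$ is the same in the constructions of $\mathbb P_{j-1}$
and $\mathbb P_j$. Let $b'$ be drawn from the conditional law of $b$ given
$\mathcal O$, conditionally independently of $b$. We claim that for small
enough $c_0$,
\begin{equation}\label{ball}
P(|b-b'|\le c_0\delta_0)\le e^{-q}.
\end{equation}

As reference law for one observation take model $0$ with $b=0$. We have
$\int f_0^2(y-t)/f_0(y)\,dy=e^{t^2}$ and
$E[\exp((Z^\top b)^2)]=(1-2|b|^2)^{-1/2}$ for fixed $b$ with $|b|\le1/2$. By
(\ref{zeta}), the $\chi^2$-divergence of either model from the reference law is
therefore at most
\[
E\big[2(e^{(Z^\top b)^2}-1)+Cg^2e^{(Z^\top b)^2}\big]\le Cq/n,
\qquad|b|\le\delta_0 .
\]
Let $\mathbb Q$ be the law of $(b,\mathcal O,b')$ under which $b$ is uniform on
the ball, $\mathcal O$ is an independent sample from the reference law, and
$b'$ is generated from $\mathcal O$ by the same Markov kernel as before. The
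density of the true law with respect to $\mathbb Q$ has second moment at most
$(1+Cq/n)^n\le e^{Cq}$. Under $\mathbb Q$ the vectors $b$ and $b'$ are
independent, so $\mathbb Q(|b-b'|\le c_0\delta_0)\le c_0^q$. By the
Cauchy--Schwarz inequality, the probability in (\ref{ball}) is at most
$(c_0e^C)^{q/2}$. The choice $c_0=e^{-C-2}$ gives the claim.

\paragraph{Replacing one observation.}
Given $\mathcal O$ and $X_j$, the conditional densities of $Y_j$ under
$\mathbb P_j$ and $\mathbb P_{j-1}$ differ by $V_j\gamma$, where
\[
\gamma(y)=E[\zeta'(y-Z_j^\top b)\mid\mathcal O,Z_j].
\]
Hence the left-hand side of (\ref{tv}) is at most $E\int|\gamma(y)|\,dy$. Let
$\phi$ be the Fourier transform of $\zeta'$. The vector $Z_j$ is standard
normal and independent of $(b,b',\mathcal O)$. So Plancherel's identity gives
\[
2\pi E\|\gamma\|_2^2
=\int|\phi(\omega)|^2E\big[e^{i\omega Z_j^\top(b-b')}\big]\,d\omega
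=\int|\phi(\omega)|^2E\big[e^{-\omega^2|b-b'|^2/2}\big]\,d\omega .
\]
From the form of $\zeta$,
\[
|\phi(\omega)|\le\pi^{1/2}g^s|\omega|\exp\big(-(|\omega|-1/g)^2/4\big).
\]
The range $|\omega|\le1/(2g)$ thus contributes at most
$C\exp(-1/(8g^2))\le Cn^{-4}$. For $|\omega|>1/(2g)$, relation (\ref{ball})
and the choice of $g$ give
\[
E\big[e^{-\omega^2|b-b'|^2/2}\big]\le e^{-q}+\exp\big(-c_0^2\delta_0^2/(8g^2)\big)
\le2n^{-4}.
\]
Since $\|\zeta'\|_2\le C$, we conclude that $E\|\gamma\|_2^2\le Cn^{-4}$. By
the Cauchy--Schwarz inequality,
\[
E\int_{|y|\le\log n}|\gamma(y)|\,dy\le C(\log n)^{1/2}n^{-2}.
\]
Finally $|\zeta'|\le f_0$, so $E\int_{|y|>\log n}|\gamma(y)|\,dy$ is at most
the probability of $|Y|>\log n$ in model $0$. Given $b$, this $Y$ is normal
with a fixed mean and variance at most $5/4$, so that probability is
$O(n^{-2})$. This establishes (\ref{tv}). \qed

\end{document}
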